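\documentclass{amsart}
\usepackage{amsthm,amssymb,enumitem}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Trace}{Trace}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\Q}}

\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title[Fermat's Last Theorem over almost all number fields]{Points of bounded degree on Fermat curves\\ and Fermat's Last Theorem over almost all number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fermat curve of large prime degree $p$ has $O_d(p\log p)$ algebraic points of degree at most $d$. As a consequence, Fermat's Last Theorem holds over almost all primitive number fields of a given degree, for all exponents from a fixed bound up to a power of the discriminant. For example, it holds for every exponent $4\le n\le Y$ over all but $O(Y^2)$ quadratic fields, real or imaginary. The results are unconditional. The main tool is a Vojta inequality for all the cyclic quotients of the Fermat curve at once.
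\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field. A solution of
\begin{equation}\label{eqn:Fermat}
x^n+y^n+z^n=0
\end{equation}
is \textbf{non-trivial} if $xyz\ne0$. We say that \textbf{Fermat's Last Theorem (FLT) holds over $F$ for the exponent $n$} if \eqref{eqn:Fermat} has no non-trivial solution in $F$. Most recent work concerns asymptotic FLT, which asks for this when $n$ is a prime exceeding some bound $B_F$. Freitas, Kraus and Siksek \cite{FKS}, building on \cite{FS}, give purely local criteria for asymptotic FLT over totally real fields. Their extension to other signatures, like the results of \cite{SS}, assumes modularity conjectures. None of these results concerns exponents below $B_F$. The next two theorems show what is known over a typical field, for very large exponents and for a fixed exponent respectively.

\begin{thm}[Freitas and Kraus \cite{FK}]
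Asymptotic FLT holds over $\Q(\sqrt{m})$ for a set of squarefree $m\ge2$ of relative density one.
\end{thm}

\begin{thm}[Debarre and Klassen \cite{DK}]
Let $n\ge7$. The curve \eqref{eqn:Fermat} has only finitely many points of degree at most $n-2$ over $\Q$.
\end{thm}

We show that over a typical field, of any signature, FLT holds for exponents as large as a power of the discriminant.

\begin{theorem}\label{thm:quad}
Let $Y\ge4$. For all but $O(Y^2)$ quadratic fields $F$, Fermat's Last Theorem holds over $F$ for every exponent $n$ with $4\le n\le Y$.
\end{theorem}

\begin{theorem}\label{thm:fields}
Let $d\ge2$ and $Y\ge2$. There is a set $\mathcal{E}$ of $O_d(Y^2)$ number fields, none equal to $\Q$, with the following property. Let $F$ be a number field and $n$ an integer, and suppose
\begin{enumerate}[label=(\alph*)]
\item $[F:\Q]\le d$;
\item no subfield of $F$ belongs to $\mathcal{E}$;
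\item $\max\{7,d+2\}\le n\le Y$.
\end{enumerate}
Then Fermat's Last Theorem holds over $F$ for the exponent $n$.
\end{theorem}

Call $F$ primitive if its only subfields are $\Q$ and $F$. For $2\le d\le5$ there are $\gg X$ primitive fields of degree $d$, of any given signature, with absolute discriminant at most $X$ \cite{DH,Bh}. So over almost all of them FLT holds for all exponents from $7$ to $Y$, for any $Y=o(X^{1/2})$. For every $d$ there are $\gg_d X^{1/2+1/d}$ primitive fields of degree $d$ with absolute discriminant at most $X$ \cite{BSW}, so we may take $Y=X^{1/4}$. Both theorems come from the following count.

\begin{theorem}\label{thm:count}
There is an absolute constant $c$ with the following property. Let $d\ge1$, and let $p\ge16000\,d^3$ be a prime. Then the curve $x^p+y^p+z^p=0$ has at most
\[
c\,d^2\,p\log p+\exp(cd^2)
\]
points of degree at most $d$ over $\Q$.
\end{theorem}

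The count is taken over all fields of degree at most $d$ together. We know of no earlier bound of this kind that is polynomial in $p$, even for $d=2$. The quantitative Mordell--Lang theorems of \cite{Re,GGK} apply to these points, but are exponential in the Mordell--Weil rank. Over a single field more is known. McCallum \cite{Mc} obtained a linear bound over $\Q$ by Chabauty's method, under a class group hypothesis. The explicit Mordell bound of Yu, Yuan and Zhou \cite{YYZ}, combined with descent, gives $p^{O_F(1)}$ points over each fixed $F$, but does not limit the number of fields having a point.

We do not prove asymptotic FLT for any new field. Over a typical quadratic field $F$, the prime exponents larger than about the square root of the discriminant are beyond our method.

\bigskip

We now describe the main ingredient. Let $p\ge5$ be prime, and let $C$ be the Fermat curve of degree $p$, with affine part
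\[
C^\circ:\ u^p+v^p=1 .
\]
Put $\lambda=u^p$. For $1\le s\le p-2$, let $X_s$ be the smooth projective model of
\[
w^p=\lambda(1-\lambda)^s ,
\]
and let $J_s$ be its Jacobian. The function $w_s=uv^s$ defines a map $C\to X_s$. The curve $X_s$ has genus $(p-1)/2$, and has a single point $O_0$, $O_1$, $O_\infty$ above each of $\lambda=0$, $1$, $\infty$. For $Q$, $Q'\in X_s(\Qbar)$, write $\langle Q,Q'\rangle_s$ for the N\'eron--Tate pairing of the classes of $Q-O_\infty$ and $Q'-O_\infty$, normalized as in \eqref{eqn:global} below. We use the same notation for points of $C$, by taking their images in $X_s$. For a point $P$ of $C$ or $X_s$ we put
\[
h(P)=h(\lambda(P))/p ,
\]
where $h$ on the right is the absolute logarithmic Weil height.

\begin{theorem}\label{thm:Vojta}
Let $p\ge1000$ be a prime, and let $P$, $P'\in C(\Qbar)$. Suppose
\begin{enumerate}[label=(\roman*)]
\item $h(P)\ge p^{13}$;
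\item $h(P')\ge p^{10}h(P)$.
\end{enumerate}
Then
\[
\sum_{s=1}^{p-2}\langle P,P'\rangle_s^2\;\le\;25\,p\,h(P)\,h(P').
\]
\end{theorem}

Vojta's inequality \cite{Vo} on $X_s$ bounds each single term by $O(p\,h(P)h(P'))$. Theorem~\ref{thm:Vojta} gives the same bound for the sum of all $p-2$ terms. So on most quotients, points of very different heights are almost exactly orthogonal. This survives taking traces to $J_s(\Q)$, whose rank is $O(p)$, and leaves room for very few points.

The proof of Theorem~\ref{thm:Vojta} follows the plan of Bombieri's version \cite{Bo} of Vojta's argument, with the diagonal replaced by a signed combination of correspondences. Points of comparable height are handled by Mumford's gap principle \cite{Mu}. Automorphisms were combined with that principle, for a different purpose, by Garcia-Fritz and Pasten \cite{GP}. Packing bounds were applied to gap principles in \cite{HV,Al,YYZ}. The rank bound is a crude form of Faddeev's descent \cite{Fa}.

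\medskip

Section~\ref{sec:heights} gives estimates for the pairings that are uniform in $p$ and $s$. Section~\ref{sec:Vojta} proves Theorem~\ref{thm:Vojta}. Section~\ref{sec:lemmas} contains the rank bound and a packing lemma, and Section~\ref{sec:count} proves Theorem~\ref{thm:count}. Theorems~\ref{thm:quad} and~\ref{thm:fields} are deduced in Section~\ref{sec:fields}. Section~\ref{sec:conj} explains what smaller ranks would give.

\section{Height pairings on the quotient curves}\label{sec:heights}

If a quantity depends on a place $\ell\le\infty$ of $\Q$ and on an embedding into $\C_\ell$ of a number field $L$ containing the data, then $\sum_\nu$ denotes its sum over all such pairs $\nu$, divided by $[L:\Q]$. Thus $h(\alpha)=\sum_\nu\log^+|\alpha|$, and $\sum_\nu\log|\alpha|=0$ for $\alpha\neq0$.

Fix $s$ and $\ell$. For $Q'\in X_s(\C_\ell)$ different from $O_\infty$, there is a unique function $N_s(\,\cdot\,,Q')$, harmonic away from $Q'$ and $O_\infty$, such that
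\begin{itemize}
\item $N_s(\,\cdot\,,Q')+\log|t|$ is harmonic near $Q'$, for a local parameter $t$ at $Q'$;
\item $N_s(\,\cdot\,,Q')+p^{-1}\log|\lambda|$ is harmonic near $O_\infty$ and vanishes there.
\end{itemize}
For finite $\ell$, harmonicity refers to the Berkovich curve \cite{Th}. In that case we use the maximum principle on affinoids, and its consequence that a harmonic function on an open disc is constant.

The value $N_s(Q,Q')$ is N\'eron's local symbol of $Q-O_\infty$ and $Q'-O_\infty$, taken with respect to the parameter $\lambda^{-1/p}$ at $O_\infty$; see \cite{Gr}. It is symmetric, and for distinct algebraic points $Q$, $Q'\ne O_\infty$ we have
\begin{equation}\label{eqn:global}
\langle Q,Q'\rangle_s=-\sum_\nu N_s(Q,Q').
\end{equation}
The group $\mu_p$ acts on $X_s$ by scaling $w$. By uniqueness, $N_s(\zeta Q,\zeta Q')=N_s(Q,Q')$ and
\begin{equation}\label{eqn:sum}
\sum_{\zeta\in\mu_p}N_s(Q,\zeta Q')=-\log|\lambda(Q)-\lambda(Q')| .
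\end{equation}
Put $c_\infty=16$, $c_p=1$, and $c_\ell=0$ otherwise.

\begin{lemma}\label{lem:local}
For distinct $Q$, $Q'\in X_s(\C_\ell)\setminus\{O_\infty\}$,
\[
N_s(Q,Q')\ge-\frac1p\log\max\{1,|\lambda(Q)|,|\lambda(Q')|\}-c_\ell .
\]
\end{lemma}

\begin{proof}
Let $R$ be the maximum in the statement, multiplied by $p^{p/(p-1)}$ if $\ell=p$. The series $(1-1/\lambda)^{1/p}$ converges for $|\lambda|>R$. Hence the part of $X_s$ where $|\lambda|>R$, including $O_\infty$, is an open disc of radius $r_0=R^{-1/p}$ with coordinate $\tau=\lambda^{-1/p}$. It contains neither $Q$ nor $Q'$. Put $\varphi=N_s(\,\cdot\,,Q')-\log r_0$. Then $\varphi$ is superharmonic away from $O_\infty$, and $\varphi-\log(|\tau|/r_0)$ is harmonic on the disc and vanishes at its centre.

If $\ell$ is finite, then $\varphi=\log(|\tau|/r_0)$ on the disc. The minimum principle gives $\varphi(Q)\ge0$, which is enough.

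For $\ell=\infty$ we use the length--area argument behind Koebe's theorem. Let $m$ be the minimum of $\varphi$ on $|\tau|=r_0/2$. Then $\varphi(Q)\ge m$, so it suffices to show $m\ge-16$. We may suppose that $\delta=-\log4-m$ is positive. For $1/4<r<1/2$, the mean of $\varphi$ on $|\tau|=rr_0$ is $\log r$, and its minimum there is at most $m$. So on each such circle $\varphi$ traverses the interval $[m,-\log4]$ at least twice. By Cauchy--Schwarz, the Dirichlet integral of $\varphi$ over $\{m<\varphi<-\log4\}$ is at least
\[
\int_{1/4}^{1/2}\frac{(2\delta)^2}{2\pi r}\,dr=\frac{2\delta^2\log2}{\pi}.
\]
This Dirichlet integral equals $2\pi\delta$, since $\varphi$ has flux $2\pi$ through each regular level set. Hence $\delta\le\pi^2/\log2$, and $m\ge-16$.
\end{proof}

\begin{lemma}\label{lem:pairing}
Let $Q$, $Q'\in X_s(\Qbar)\setminus\{O_0,O_1,O_\infty\}$.
\begin{enumerate}[label=(\roman*)]
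\item If $Q\ne Q'$, then $\langle Q,Q'\rangle_s\le h(Q)+h(Q')+17$.
\item If $w(Q)\ne w(Q')$, then $\langle Q,Q'\rangle_s\ge-s\,(h(Q)+h(Q')+18)$.
\item $\langle Q,Q\rangle_s\ge(p-1)(h(Q)-18)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eqn:global} and Lemma~\ref{lem:local}.

For (ii), write $\Div(w-w(Q'))=Q'+Q_1+\dots+Q_s-(s+1)O_\infty$. No $Q_i$ equals $Q$. For every algebraic $\alpha$, the height of $\alpha(1-\alpha)^s$ differs from $(s+1)h(\alpha)$ by at most $(s+1)\log2$. Hence $h(Q_i)\le h(Q')+1$. Now apply (i) to $\langle Q,Q'\rangle_s=-\sum_i\langle Q,Q_i\rangle_s$.

For (iii), note that Lemma~\ref{lem:local} and its proof remain valid with $(\lambda,O_\infty)$ replaced by $(1/\lambda,O_0)$. By \eqref{eqn:sum} we have $N_s(O_0,Q')=-p^{-1}\log|\lambda(Q')|$. So the local function for this new pair is
\[
N_s(Q,Q')+p^{-1}\log|\lambda(Q)\lambda(Q')| .
\]
Let $\alpha=\lambda(Q)$ and $\zeta\ne1$. We obtain
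\[
N_s(Q,\zeta Q)\ge p^{-1}\log|1/\alpha|-c_\ell\qquad\text{if }|\alpha|\le1 .
\]
The pair $(1/(1-\lambda),O_1)$ gives the same bound with $1-\alpha$ in place of $\alpha$. Together with Lemma~\ref{lem:local}, these bounds yield
\[
N_s(Q,\zeta Q)\ge\frac1p\Bigl(\log^+\frac1{|\alpha|}+\log^+\frac1{|1-\alpha|}-\log^+|\alpha|\Bigr)-c_\ell ,
\]
with a further loss of at most $p^{-1}\log4$ when $\ell=\infty$. Summing over $\nu$ and using $h(1-\alpha)\ge h(\alpha)-\log2$, we get $\langle Q,\zeta Q\rangle_s\le-h(Q)+18$. Finally, $\sum_\zeta(\zeta Q-O_\infty)$ is principal, so $\langle Q,Q\rangle_s=-\sum_{\zeta\ne1}\langle Q,\zeta Q\rangle_s$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Vojta}}\label{sec:Vojta}

Write $h=h(P)$ and $h'=h(P')$. The hypotheses imply that $P$, $P'$ are non-trivial and that $\lambda(P)\ne\lambda(P')$. It is enough to prove
\begin{equation}\label{eqn:goal}
\sum_s b_s\langle P,P'\rangle_s\le5\|b\|\sqrt{phh'}
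\end{equation}
for every non-zero $b=(b_s)\in\Z^{p-2}$, where $\|b\|$ is the Euclidean norm. After replacing $b$ by a positive multiple, we can choose integers $A$, $A'$ such that
\begin{equation}\label{eqn:AA}
Ah\text{ and }A'h'\text{ lie between }\|b\|\sqrt{phh'}\text{ and }1.1\,\|b\|\sqrt{phh'} .
\end{equation}
Put $b_s^\pm=\max\{\pm b_s,0\}$, $B^\pm=\sum b_s^\pm$ and $B=B^++B^-$. Then
\begin{equation}\label{eqn:sizes}
AA'\ge p\|b\|^2\ge B^2,\qquad A'\le B\le p^{-5}A,\qquad A'\le p^{-9}A .
\end{equation}
We remain free to multiply $(b,A,A')$ by a large positive integer.

\subsection*{An auxiliary function}
On $C\times C$, a prime marks the functions coming from the second factor. Let $\Gamma=\mu_p^2$ act on $C$ by scaling $u$ and $v$. The divisor $Z$ of zeros of $\lambda-\lambda'$ is the sum of the graphs $\Delta_\gamma$, for $\gamma\in\Gamma$. Let $\Gamma_s$ be the stabilizer of $w_s$, and let $Z_s=\sum_{\gamma\in\Gamma_s}\Delta_\gamma$. Put
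\[
E=B^+Z-\sum_sb_sZ_s,\qquad D=A+pB^+-\sum_sb_s,\qquad D'=A'+pB^+-\sum_sb_s .
\]
The divisor $E$ is effective and defined over $\Q$. We write regular functions on $C^\circ\times C^\circ$ in the basis $u^iv^ju'^kv'^l$ with $0\le j,l<p$. Such a monomial has bidegree $(i+j,k+l)$.

\begin{lemma}\label{lem:Siegel}
After scaling $(b,A,A')$, there is a non-zero $f$ of bidegree at most $(D,D')$ that vanishes along $E$ with multiplicity, and whose coefficients are integers with absolute values summing to at most $\exp(73p^3A)$.
\end{lemma}

\begin{proof}
Let $H$, $H'$ be the pull-backs of a line section from the two factors. Then $H\cdot H'=p^2$, $Z\sim p(H+H')$ and $Z_s\cdot H=Z_s\cdot H'=p^2$. As $\Gamma_s$ acts freely on $C$, we have $Z_s^2=p\Delta_1^2=p^2(3-p)$. For $s\ne t$ we have $\Gamma=\Gamma_s\times\Gamma_t$, so $Z_s\cdot Z_t=\Delta_1\cdot Z=2p^2$. Hence the classes $Z_s-H-H'$ are orthogonal to $H$, to $H'$ and to each other, and have square $-p^2(p-1)$.

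The functions of bidegree at most $(D,D')$ vanishing along $E$ are the sections of
\[
V=DH+D'H'-E\;\sim\;AH+A'H'+\sum_sb_s(Z_s-H-H').
\]
We have $V\cdot(H+H')>0$ and
\[
V^2=p^2\bigl(2AA'-(p-1)\|b\|^2\bigr)\ge p^2AA' .
\]
By Riemann--Roch, after scaling, these sections form a $\Q$-vector space of dimension $k\ge p^2AA'/3$.

To describe this space by equations with small coefficients, put
\[
\Pi=\prod_s(w_s-w_s')^{b_s^+}\Bigl(\frac{w_s^p-w_s'^{\,p}}{w_s-w_s'}\Bigr)^{b_s^-}.
\]
The function $w_s^p-w_s'^{\,p}$ vanishes simply along each component of $Z$. So the part of $\Div\Pi$ supported on $Z$ is $B^-Z+\sum b_sZ_s=BZ-E$. Since $C^\circ\times C^\circ$ is smooth, $f$ vanishes along $E$ if and only if
\begin{equation}\label{eqn:system}
f\,\Pi=(\lambda-\lambda')^Bg
\end{equation}
for some regular function $g$. The degree of $\Pi$ in each factor is at most $p^2B$. As $u$ is not a zero divisor modulo $u^p+v^p$, comparison of leading forms shows that $g$ has bidegree at most $(D+p^2B,D'+p^2B)$.

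Regard \eqref{eqn:system} as a linear system in the coefficients of $f$ and $g$. By \eqref{eqn:sizes} it has $m\le8p^4AB$ unknowns, and its space of solutions has dimension $k$. Each substitution $v^p=1-u^p$ at most doubles the sum of the absolute values of the coefficients. So the entries of the system are integers of size at most $p^B4^{pB+1}\le e^{2pB}$. By scaling, we may assume $m\le e^{pB}$. Siegel's lemma, applied to $m-k$ independent equations, gives a non-zero integral solution whose entries have logarithmic size at most
\[
3pB\cdot\frac mk\le\frac{72p^3B^2}{A'}\le72p^3A .
\]
Since $f$ determines $g$, we have $f\ne0$.
\end{proof}

\subsection*{A non-zero Taylor coefficient}
Expand $f$ at $(P,P')$ as
\[
f=\sum_{i,j}f_{ij}\,(\lambda-\lambda(P))^i(\lambda'-\lambda(P'))^j ,
\]
and fix $(i,j)$ with $f_{ij}\ne0$ and $i/A+j/A'$ minimal.

\begin{lemma}\label{lem:index}
We have $i/A+j/A'\le4p^{-3/2}$.
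\end{lemma}

\begin{proof}
We use Roth's lemma in two variables \cite[Lemma 6.3.7]{BG}. Let $W\ne0$ be a polynomial with algebraic coefficients and partial degrees at most $d_1$, $d_2$. Let $\xi\in\Qbar^2$ and $0<\sigma\le1/2$. Suppose
\[
d_2\le\sigma d_1,\qquad \min\{d_1h(\xi_1),\,d_2h(\xi_2)\}\ge\sigma^{-1}(h(W)+8d_1).
\]
Then the index of $W$ at $\xi$, with respect to $(d_1,d_2)$, is at most $4\sqrt\sigma$.

Let $f^\natural\in\Z[\lambda,\lambda']$ be the product of the $p^4$ translates of $f$ under $\Gamma\times\Gamma$. Its partial degrees are at most $p^3D$ and $p^3D'$. The multiplicities of $E$ add up to $p^2B^+-p\sum b_s$. Hence
\[
f^\natural=(\lambda-\lambda')^{p^4B^+-p^3\sum b_s}\,W ,
\]
where $W\in\Z[\lambda,\lambda']$ has partial degrees at most $d_1=p^3A$ and $d_2=p^3A'$. The polynomials $W$ and $f^\natural$ have the same Mahler measure, and $|f|\le4\exp(73p^3A)$ where $|\lambda|=|\lambda'|=1$. Therefore
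\[
h(W)\le p^4(73p^3A+\log4)+(d_1+d_2)\log2\le74p^7A .
\]
Take $\sigma=p^{-9}$ and $\xi=(\lambda(P),\lambda(P'))$. The first hypothesis holds by \eqref{eqn:sizes}. For the second, the left side is at least $p^4Ah/1.1\ge p^{17}A/1.1$, and the right side is at most $75p^{16}A$. So $W$ has index at most $4p^{-9/2}$. The index is additive on products, and $\lambda-\lambda'$ does not vanish at $(P,P')$. So the index of $f$ is at most that of $W$.
\end{proof}

\subsection*{Local estimates}
Fix a place $\ell$. For non-trivial $T$, $T'\in C(\C_\ell)$, with images $T_s$, $T_s'$ in $X_s$ and with $\lambda(T)\ne\lambda(T')$, put
\[
\Psi(T,T')=-B^+\log|\lambda(T)-\lambda(T')|-\sum_sb_sN_s(T_s,T_s').
\]
By \eqref{eqn:sum},
\begin{equation}\label{eqn:Psi}
\Psi(T,T')=\sum_s\Bigl(b_s^-N_s(T_s,T_s')+b_s^+\sum_{\zeta\ne1}N_s(T_s,\zeta T_s')\Bigr).
\end{equation}
The coefficients here are non-negative, with sum at most $pB$. The function $\Psi$ has logarithmic poles along $E$. Put $\kappa_\infty=74p^3A$, $\kappa_p=A$, and $\kappa_\ell=0$ otherwise.

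\begin{lemma}\label{lem:max}
We have
\[
\log|f|+\Psi\le\frac Ap\log^+|\lambda|+\frac{A'}p\log^+|\lambda'|+\kappa_\ell .
\]
\end{lemma}

\begin{proof}
Put $\Phi=\log|f|+\Psi$. If $\ell=\infty$, take $R=4$ and $R'=2$. Otherwise take any $R>R'>1$ in $|\C_\ell^\times|$. Suppose first that $|\lambda|=R$ and $|\lambda'|=R'$. Applying Lemma~\ref{lem:local} to all but one of the terms of \eqref{eqn:sum} gives
\[
N_s(T_s,\zeta T_s')\le-\log|\lambda-\lambda'|+\log R+(p-1)c_\ell\le pc_\ell .
\]
So $\Psi\le p^2Bc_\ell$ there. By Lemma~\ref{lem:Siegel} and \eqref{eqn:sizes}, we get $\Phi\le\kappa_\infty$ if $\ell=\infty$. If $\ell$ is finite, we get $\Phi\le\kappa_\ell+p^{-1}(D\log R+D'\log R')$.

Since $f$ vanishes along $E$, the function $\Phi$ is subharmonic on $C^\circ$ in each variable when the other is fixed. As $|\lambda|\to\infty$ with $T'$ fixed,
\[
\Phi\le\Bigl(\frac Dp-B^++\frac1p\sum_sb_s\Bigr)\log|\lambda|+O(1)=\frac Ap\log|\lambda|+O(1).
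\]
Fix $T'$ with $|\lambda'|=R'$. Apply the maximum principle to $\Phi$ on $|\lambda|\le R$, and to $\Phi-(A/p)\log|\lambda|$ on $|\lambda|\ge R$. This extends our bound to all $T$, at the cost of adding $(A/p)\log^+|\lambda|$. Now fix $T$ and argue likewise in $T'$. For finite $\ell$, let $R$ and $R'$ tend to $1$.
\end{proof}

Now embed the field of definition of $P$ and $P'$ in $\C_\ell$. Put $\theta_\infty=1/2$, $\theta_p=p^{-2}$, and $\theta_\ell=1$ otherwise. Let
\[
r=\theta_\ell\min\{1,|\lambda(P)|,|1-\lambda(P)|\}.
\]
The binomial series gives a neighbourhood $U$ of $P$ that $\lambda$ maps isomorphically onto the open disc of radius $r$ about $\lambda(P)$. If $\ell=\infty$, this holds even for the radius $2r$. Define $r'$ and $U'$ in the same way from $P'$.

\begin{lemma}\label{lem:disc}
There is a meromorphic function $\psi$ on $U\times U'$, with divisor $-E$, such that $\Psi-\log|\psi|$ vanishes at $(P,P')$. It can be chosen so that this difference is identically zero if $\ell$ is finite, and at most $2pB$ in absolute value if $\ell=\infty$.
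\end{lemma}

\begin{proof}
By \eqref{eqn:Psi}, we may treat each term $N_s(T_s,\zeta T_s')$ separately. Identify $U$, $U'$ with their images in $X_s$ under $T\mapsto T_s$ and $T'\mapsto\zeta T_s'$.

Let $\ell$ be finite. If the two discs are disjoint, then $N_s$ is harmonic in each variable, and so is constant. Otherwise one disc contains the other. The same argument on the larger disc then shows that $N_s+\log|\lambda-\lambda'|$ is constant.

Let $\ell=\infty$. Let $\omega$ be a normalized basis of holomorphic differentials on $X_s$, with period matrix $\Omega$. Let $I(T)$ and $I'(T')$ be the integrals of $\omega$ from the centres of $U$ and $U'$. We use the classical formula for the archimedean symbol in terms of the prime form. It expresses $N_s$ on $U\times U'$ as the sum of the following:
\begin{itemize}
\item minus the logarithm of the absolute value of the prime form;
\item a harmonic function of $T$ and a harmonic function of $T'$;
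\item the term $\pm2\pi\,(\operatorname{Im}I(T))^t(\operatorname{Im}\Omega)^{-1}\operatorname{Im}I'(T')$.
\end{itemize}
The first two items give the logarithm of the absolute value of a meromorphic function with the required pole. The third vanishes at the centre. To bound it, note that $\overline{I(T)}{}^t(\operatorname{Im}\Omega)^{-1}I(T)$ is the maximum of $|\int\eta|^2$ along the same path, over holomorphic $\eta$ with $\frac{\sqrt{-1}}2\int_{X_s}\eta\wedge\overline\eta=1$. Scale the disc of radius $2r$ to $|t|<1$. The mean value inequality gives $|\eta/dt|\le2/\sqrt\pi$ for $|t|\le1/2$, so the maximum is at most $1/\pi$. The same holds for $I'$. By Cauchy--Schwarz, the third item has absolute value at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Vojta}]
The function $f\psi$ is analytic on $U\times U'$. By the minimality of $(i,j)$, its Taylor coefficient of order $(i,j)$ at $(P,P')$ is $f_{ij}\psi(P,P')$. Cauchy's inequality, with Lemmas~\ref{lem:max} and~\ref{lem:disc}, gives
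\[
\log|f_{ij}|+\Psi(P,P')\le\frac Ap\log^+|\lambda(P)|+\frac{A'}p\log^+|\lambda(P')|+i\log\frac1r+j\log\frac1{r'}+\kappa_\ell' .
\]
Here $\kappa'_\infty=\kappa_\infty+A$, and $\kappa'_\ell=\kappa_\ell$ for finite $\ell$.

Sum over $\nu$. By the product formula and \eqref{eqn:global}, the left side becomes $\sum b_s\langle P,P'\rangle_s$. On the right,
\[
\sum_\nu\log(1/r)\le h(\lambda(P))+h(1-\lambda(P))+\log(2p^2)\le3ph ,
\]
and similarly for $r'$. By Lemma~\ref{lem:index},
\[
\sum_sb_s\langle P,P'\rangle_s\le(1+12p^{-1/2})(Ah+A'h')+75p^3A\le2(Ah+A'h').
\]
Now \eqref{eqn:goal} follows from \eqref{eqn:AA}.
\end{proof}

\section{A rank bound and a packing lemma}\label{sec:lemmas}

\begin{lemma}\label{lem:rank}
For $1\le s\le p-2$ we have $\rank J_s(\Q)\le2p$.
\end{lemma}

\begin{proof}
Let $L=\Q(\zeta)$, where $\zeta$ has order $p$. The ring $\Z[\zeta]$ acts on $J_s$, which has good reduction away from $p$. The isogeny $1-\zeta$ has degree $p$. Its kernel is generated by $O_0-O_\infty$, and so is isomorphic to $\mu_p$ over $L$. Thus $J_s(L)/(1-\zeta)J_s(L)$ embeds in the subgroup of $L^\times/L^{\times p}$ of classes unramified outside $p$. This subgroup has dimension $(p+1)/2+t$, where $t$ is the $p$-rank of the class group of $L$.

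Every ideal class contains an integral ideal of norm at most $p^{(p-2)/2}$. So the class number is at most $p^{p-2}\zeta_L(2)\le p^{p-2}(\pi^2/6)^{p-1}$, whence $t\le p-2+(p-1)/2$. It follows that $J_s(L)\otimes\Q$ has dimension at most $2p$ over $\Q(\zeta)$. The group $\Gal(L/\Q)$ acts semilinearly on it, so the invariants $J_s(\Q)\otimes\Q$ have this same dimension over $\Q$.
\end{proof}

The first part of the next lemma is Welch's bound \cite{We}. The second is an instance of the linear programming method of \cite{DGS}.

\begin{lemma}\label{lem:pack}
Let $e_1,\dots,e_m$ be unit vectors in a Euclidean space of dimension at most $\rho$, and put $\Sigma=\sum_{i,j}(e_i\cdot e_j)^2$.
\begin{enumerate}[label=(\roman*)]
\item We have $m^2\le\rho\Sigma$.
\item Suppose $d\ge1$, $p\ge288d^2$, $\rho\le2p$, and $e_i\cdot e_j\le6d/p$ for $i\ne j$. Then $\Sigma\le192dm$ and $m\le192d\rho$.
\end{enumerate}
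\end{lemma}

\begin{proof}
The symmetric operator $S=\sum e_ie_i^t$ has trace $m$, and $\Trace(S^2)=\Sigma$. This gives (i).

For (ii), put $\varepsilon=6d/p$ and $a=1/(24d)$. Then $a\ge2\varepsilon$ and $\varepsilon a\rho\le1/2$. Sum the polynomial
\[
(t-\varepsilon)(t+a)^2=t^3+(2a-\varepsilon)t^2+a(a-2\varepsilon)t-\varepsilon a^2
\]
over the $m^2$ values $t=e_i\cdot e_j$. Only the diagonal terms can be positive, so the sum is at most $4m$. The sums of $t$ and of $t^3$ are the squared norms of $\sum e_i$ and $\sum e_i^{\otimes3}$, so they are non-negative. Using (i), we obtain
\[
4m\ge a\Sigma-\varepsilon a^2m^2\ge a\Sigma/2 .
\]
This bounds $\Sigma$, and (i) then bounds $m$.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}\label{sec:count}

Let $p\ge16000d^3$, and put $K=1600d^2$, so that $p\ge10dK$. Let
\[
\rho=\max\{1,\rank J_1(\Q),\dots,\rank J_K(\Q)\}.
\]
By Lemma~\ref{lem:rank}, $\rho\le2p$.

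Only three trivial points of $C$ have degree at most $d$. Distinct non-trivial points of degree at most $d$ have distinct values of $\lambda$. Otherwise a primitive $p$-th root of unity would lie in a field of degree at most $d^2<p-1$. In particular these points have distinct images in each $X_s$.

There are at most $\exp(O(d^2))$ algebraic numbers $u$ of degree at most $d$ and height less than $100$, as one sees by bounding the coefficients of the minimal polynomial. Since $h(P)=h(u(P))$, it remains to count the points with $h(P)\ge100$.

Let $\mathcal{S}$ be a finite set of pairwise non-conjugate points of degree at most $d$ with $h(P)\ge100$. Let $P\in\mathcal{S}$ have conjugates $P=P_1,\dots,P_k$. Call $s\in\{1,\dots,K\}$ \textbf{good} for $P$ if the numbers $w_s(P_i)$ are distinct. Let $\xi_s(P)\in J_s(\Q)\otimes\R$ be the average over $i$ of the classes of $(P_i)_s-O_\infty$. We give $J_s(\Q)\otimes\R$ its N\'eron--Tate scalar product.

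\begin{lemma}\label{lem:good}
Let $P\in\mathcal{S}$. Fewer than $d$ values of $s$ fail to be good for $P$. If $s$ is good for $P$, then $|\xi_s(P)|^2\ge p\,h(P)/(2d)$.
\end{lemma}

\begin{proof}
If $s$ is not good, then $w_s(P)=w_s(P_i)$ for some $i>1$. Suppose the same $i$ serves for two values of $s$. Then $u(P_i)/u(P)$ and $v(P_i)/v(P)$ are roots of unity. So $\lambda(P_i)=\alpha\lambda(P)$ and $1-\lambda(P_i)=\beta(1-\lambda(P))$ for roots of unity $\alpha$, $\beta$. As $\lambda(P_i)\ne\lambda(P)$, we have $\alpha\ne\beta$. Then $\lambda(P)=(1-\beta)/(\alpha-\beta)$ has height at most $\log4$, a contradiction. This proves the first claim.

Let $s$ be good, and put $h=h(P)$. By parts (ii) and (iii) of Lemma~\ref{lem:pairing},
\[
k\,|\xi_s(P)|^2\ge(p-1)(h-18)-dK(2h+18)\ge ph/2 .\qedhere
\]
\end{proof}

Put $e_s(P)=\xi_s(P)/|\xi_s(P)|$ if $s$ is good for $P$, and $e_s(P)=0$ otherwise. Divide $\mathcal{S}$ into the layers
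\[
\mathcal{S}_k=\{P\in\mathcal{S}: 2^k\le h(P)<2^{k+1}\},
\]
and put
\[
\Sigma_s(k,k')=\sum_{P\in\mathcal{S}_k,\ P'\in\mathcal{S}_{k'}}\bigl(e_s(P)\cdot e_s(P')\bigr)^2 .
\]

\begin{lemma}\label{lem:layers}
For all $k$, $k'$ and all $s\le K$,
\[
\#\mathcal{S}_k\le384d\rho,\qquad \Sigma_s(k,k')\le96d\,(\#\mathcal{S}_k+\#\mathcal{S}_{k'}).
\]
\end{lemma}

\begin{proof}
Let $P\ne P'$ lie in $\mathcal{S}_k$. Averaging Lemma~\ref{lem:pairing}(i) over their conjugates gives
\[
\xi_s(P)\cdot\xi_s(P')\le h(P)+h(P')+17\le3\sqrt{h(P)h(P')}.
\]
By Lemma~\ref{lem:good}, $e_s(P)\cdot e_s(P')\le6d/p$. So Lemma~\ref{lem:pack}(ii) applies to the non-zero vectors $e_s(P)$ with $P\in\mathcal{S}_k$. Some $s$ is good for at least half of $\mathcal{S}_k$, and this gives the first bound. We also obtain the second bound for $k=k'$.

In general $\Sigma_s(k,k')=\Trace(S_kS_{k'})$, where $S_k=\sum_{P\in\mathcal{S}_k}e_s(P)e_s(P)^t$. Hence $2\Sigma_s(k,k')\le\Sigma_s(k,k)+\Sigma_s(k',k')$.
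\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $\Lambda=\lceil13\log_2p\rceil$. The layers with $k<\Lambda$ contain at most $384d\rho\Lambda$ points. Let $M$ be the number of points in the remaining layers, and let $M_s$ be the number of these for which $s$ is good. By Lemma~\ref{lem:good}, $\sum_{s\le K}M_s\ge KM/2$. Cauchy--Schwarz and Lemma~\ref{lem:pack}(i) give
\begin{equation}\label{eqn:Welch}
\frac{KM^2}4\le\sum_{s\le K}M_s^2\le\rho\sum_{s\le K}\ \sum_{k,k'\ge\Lambda}\Sigma_s(k,k').
\end{equation}

By Lemma~\ref{lem:layers}, the terms with $|k-k'|<\Lambda$ contribute at most $384Kd\Lambda M$ to the double sum.

Now let $P\in\mathcal{S}_k$ and $P'\in\mathcal{S}_{k'}$, where $k\ge\Lambda$ and $k'\ge k+\Lambda$. Theorem~\ref{thm:Vojta} applies to every pair of conjugates of $P$ and $P'$. By convexity,
\[
\sum_{s\le K}\bigl(\xi_s(P)\cdot\xi_s(P')\bigr)^2\le25p\,h(P)h(P').
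\]
By Lemma~\ref{lem:good}, $\sum_{s\le K}(e_s(P)\cdot e_s(P'))^2\le100d^2/p$. So the terms with $|k-k'|\ge\Lambda$ contribute at most $100d^2M^2/p$.

As $\rho\le2p$ and $K=1600d^2$, the inequality \eqref{eqn:Welch} becomes
\[
\frac{KM^2}4\le384K d\rho\Lambda M+\frac{KM^2}8 .
\]
Thus $M\le3072d\rho\Lambda$, and $\#\mathcal{S}\le3456d\rho\Lambda$. Each point of $\mathcal{S}$ has at most $d$ conjugates. Therefore the number of points of $C$ of degree at most $d$ is at most
\begin{equation}\label{eqn:final}
O(d^2\rho\log p)+\exp(O(d^2)),
\end{equation}
with absolute implied constants. The theorem follows since $\rho\le2p$.
\end{proof}

\section{Proof of Theorems~\ref{thm:quad} and~\ref{thm:fields}}\label{sec:fields}

\subsection*{Proof of Theorem~\ref{thm:fields}}
Put $n_0=\max\{7,d+2\}$ and $p_0=16000d^3$. Let $\mathcal{N}$ consist of the primes in $[p_0,Y]$ and the integers in $[n_0,n_0p_0]$. Let $\mathcal{E}$ be the set of fields of definition of the non-trivial points of degree at most $d$ on the Fermat curves with exponent in $\mathcal{N}$. By Wiles' theorem \cite{Wi}, $\Q\notin\mathcal{E}$.

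By the theorem of Debarre and Klassen, the exponents in $[n_0,n_0p_0]$ contribute $O_d(1)$ fields. By Theorem~\ref{thm:count} and Chebyshev's estimate, the primes contribute
\[
\ll_d\sum_{p\le Y}p\log p\ll Y^2
\]
fields.

Every $n$ with $n_0\le n\le Y$ has a divisor $m\in\mathcal{N}$. Indeed, if all prime factors of $n$ are less than $p_0$, then the least divisor $m\ge n_0$ of $n$ is less than $n_0p_0$. A non-trivial solution $(x,y,z)$ of \eqref{eqn:Fermat} in $F$ gives the non-trivial point $(x^{n/m}:y^{n/m}:z^{n/m})$ on the curve of exponent $m$. Its field of definition is a subfield of $F$ belonging to $\mathcal{E}$, contrary to (b). \qed

\subsection*{Proof of Theorem~\ref{thm:quad}}
Theorem~\ref{thm:fields} with $d=2$ covers $7\le n\le Y$. The Fermat curves of exponents $4$, $5$ and $6$ have only finitely many quadratic points. This is due to Aigner \cite{Ai} for $n=4$ and $6$, and to Gross and Rohrlich \cite{GR} for $n=5$. \qed

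\section{A conjectural improvement}\label{sec:conj}

By \eqref{eqn:final}, the factor $p$ in Theorem~\ref{thm:count} comes only from the rank bound of Lemma~\ref{lem:rank}. Suppose that $\rank J_s(\Q)\ll_\varepsilon p^\varepsilon$ for all $s$ and every $\varepsilon>0$, which is plausible but unproved. Then the same argument replaces $O(Y^2)$ by $O(Y^{1+\varepsilon})$ in Theorems~\ref{thm:quad} and~\ref{thm:fields}. Over almost all quadratic fields of absolute discriminant at most $X$, FLT would then hold for all exponents from $4$ to $X^{1-\varepsilon}$. Going substantially further would need a new idea, since our method bounds the number of points for each exponent and cannot show that this number is zero.

\end{document}
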